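# Super-approximation in positive characteristic for all moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a finitely generated Zariski-dense subgroup of an absolutely almost simple group over a global function field. Under a mild restriction on the characteristic, we prove that the congruence quotients of Γ, taken over all moduli, form a family of expanders. This was open even for prime moduli and SL₂. The main new ingredient is a sum-product theorem for traces, proved by adapting the quotient-set method of Guth, Katz and Zahl.

## 1. Introduction

Let $F$ be a global function field of characteristic $p$. Let $O\subset F$ be the ring of functions regular outside a finite nonempty set of places, for example $\mathbb F_q[t]$. A group $\Gamma\le \mathrm{GL}_m(O)$ with a finite symmetric generating set $\Omega$ has *super-approximation* if the Cayley graphs of its reductions modulo all nonzero ideals of $O$ form a family of expanders.

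**Theorem 1.** *Let $\Gamma\le\mathrm{GL}_m(O)$ be finitely generated, and suppose that the identity component $G$ of its Zariski closure is absolutely almost simple. Assume $p\ge5$, and assume $p\nmid \ell+1$ if $G$ has type $A_\ell$. Then $\Gamma$ has super-approximation.*

For example, if $p\nmid 6m$, every finitely generated Zariski-dense subgroup of $\mathrm{SL}_m(\mathbb F_q[t])$ expands uniformly modulo all nonzero polynomials. In particular, it has a spectral gap on its closure in $\mathrm{SL}_m(\mathbb F_q[[t]])$.

**Previous results.** In characteristic zero, the theory began with Bourgain and Gamburd [BG1]. Square-free moduli were treated in [BGS, Va, SGV], prime powers in [BG2, SG], and arbitrary moduli for simple groups in [BV, HS].

For general Zariski-dense groups in positive characteristic, the known results restrict the moduli.

- Bradford [Br] treated $\mathrm{SL}_2(\mathbb F_p[t])$ for square-free moduli, with conditions on the degrees of their irreducible factors.
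- Longo and Salehi Golsefidy [LSG] treated simply connected absolutely almost simple groups with trace field $\mathbb F_p(t)$, $p>5$. Their moduli are square-free, and the degrees of the irreducible factors must be distinct and have no small prime divisors.
- Becker and Breuillard [BB, §1, Remark (g)] list the extension to positive characteristic as an open problem. They note that their method handles primes of prime degree, or most primes, and that "getting all prime ideals requires a new idea".

Theorem 1 places no restriction on the modulus or on the trace field. It proves, for the groups it covers, the super-approximation conjecture of [LSG, §1.2]. We do not treat general perfect groups or the excluded characteristics.

**Method.** Following Garaev [Ga], Guth, Katz and Zahl [GKZ] study the quotient set $(A-A)/(A-A)$. A gap in this set produces growth. If there is no gap, closure under a few simple operations forces it to be dense. They also cut off bad denominators, and they recover the resolution lost in clearing a denominator by adding a copy of the set at the coarse scale.

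We use these ideas in the global ring $O$. Gaps can occur only boundedly often, after which a closure argument shows that the quotient set contains every element of small height (Proposition 3). The cutoff becomes a height bound, and the recovery of resolution becomes inequality (4). The result is a sum-product theorem for traces modulo an arbitrary ideal (Theorem 7). It excludes concentration on subfields, on diagonals and on all other small subrings at once. Sections 6–8 deduce Theorem 1 by the Bourgain–Gamburd method.

## 2. Preliminaries

Constants may depend on $O$, $\Gamma$ and $\Omega$. We assume $1\in\Omega$ and let $\mu$ be the uniform measure on $\Omega$. Put $d=\dim G$ and $\chi=\operatorname{tr}\circ\operatorname{Ad}$. By our assumption on $p$, the centre of $G$ has order prime to $p$, and its Lie algebra is simple and is an absolutely irreducible $G$-module.

### 2.1 The ring

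Choose $t$ so that $O$ is a free $\mathbb F_p[t]$-module, with basis $\omega_1=1,\dots,\omega_r$. Let $O_h$ be the $\mathbb F_p$-span of the elements $t^i\omega_j$ with $0\le i<h$. Write $\deg\mathfrak a=\dim_{\mathbb F_p}O/\mathfrak a$ and $\deg x=\deg(xO)$. For a constant $c_0$,

$$|O_h|=p^{rh},\quad O_hO_{h'}\subset O_{h+h'+c_0},\quad O_{jh}=\bigoplus_{i<j}t^{ih}O_h,\quad \deg x\le r(h+c_0)\ \ (0\ne x\in O_h).\tag{1}$$

Every nonzero ideal $\mathfrak a$ contains a nonzero polynomial in $t$ of $t$-degree at most $\deg\mathfrak a$. If it contains one of $t$-degree at most $h$, then $O_h$ surjects onto $O/\mathfrak a$.

There are finitely many primes of each degree. Hence, uniformly for $\mathfrak a=\prod\mathfrak p^{e_\mathfrak p}$ of degree at most $n$,

$$\sum_{\mathfrak p\mid\mathfrak a}\log(2e_\mathfrak p\deg\mathfrak p)=o(n).\tag{2}$$

In particular, $\mathfrak a$ has $o(n)$ prime factors and $p^{o(n)}$ divisors.

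### 2.2 A reduction

The following lemma is a standard fact about trace fields, going back to Vinberg.

**Lemma 2.** *Let $\Lambda\le G(F)$ be Zariski dense, with $\chi(\Lambda)$ contained in a subfield $F'$. Then $\operatorname{Ad}G$ has an $F'$-form $G'$ with $\operatorname{Ad}\Lambda\le G'(F')$. Moreover $\chi(\gamma)\in F'$ for every $\gamma\in G(F)$ normalizing $\Lambda$.*

*Proof.* By Burnside's theorem and nondegeneracy of the trace form, the $F'$-span $\mathcal A$ of $\operatorname{Ad}\Lambda$ is an $F'$-form of $\operatorname{End}(\operatorname{Lie}G)$. The group $\operatorname{Ad}G$ is the closure of a set of $F'$-points, so it is defined over $F'$. So is its Lie algebra $\operatorname{ad}(\operatorname{Lie}G)\cong\operatorname{Lie}G$. A normalizing element preserves $\mathcal A$, and hence preserves this $F'$-form of $\operatorname{Lie}G$. ∎

Super-approximation passes from a finite-index subgroup to the whole group. It also passes to homomorphic images that are continuous in the congruence topologies. So we may assume $\Gamma\le G(F)$.

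Let $F'$ be the field generated by $\chi(\Gamma)$. It is infinite by Lemma 2, so it is a global field. Let $\widetilde G$ be the simply connected cover of $G'$. The cokernel of $\widetilde G(F')\to G'(F')$ is abelian of finite exponent. Hence some finitely generated $\widetilde\Gamma\le\widetilde G(F')$ maps onto a finite-index subgroup of $\Gamma$ under the isogeny $\widetilde G_F\to G$. By Lemma 2, $\chi(\widetilde\Gamma)$ still generates $F'$.

Isogenies are finite, so $\widetilde\Gamma$ is bounded at every place of $F'$ below a prime of $O$. Being infinite, it is unbounded at some other place. Thus $O\cap F'$ is a ring of the same kind as $O$, and $\widetilde\Gamma$ preserves a lattice over it in a faithful representation. Take the schematic closure of $\widetilde G$ and apply group smoothening [BLR, §7.1] at finitely many primes. Since $\widetilde\Gamma\to\Gamma$ is continuous, we may make the following assumption.

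> **Standing assumption.** $G$ is simply connected, $\mathcal G$ is a smooth affine model of $G$ over $O$, $\Gamma\le\mathcal G(O)$ is Zariski dense, and $\chi(\Gamma)$ generates $F$.

Let $\mathfrak g=\operatorname{Lie}\mathcal G$. Write $\pi_\mathfrak b$ for reduction modulo $\mathfrak b$, and $\mathcal G[\mathfrak b]$ for its kernel in $\mathcal G(\widehat O)$ or in a finite quotient $\mathcal G(O/\mathfrak a)$. By smoothness, if $\mathfrak b\mid\mathfrak a\mid\mathfrak b^2$, there is a conjugation-equivariant isomorphism

$$\mathcal G[\mathfrak b]/\mathcal G[\mathfrak a]\cong\mathfrak b\mathfrak g/\mathfrak a\mathfrak g.\tag{3}$$

The $\operatorname{End}_O(\mathfrak g)$-submodules on the right are the $\mathfrak a'\mathfrak g/\mathfrak a\mathfrak g$ with $\mathfrak b\mid\mathfrak a'\mid\mathfrak a$. They correspond to the subgroups $\mathcal G[\mathfrak a']$.

Fix $\gamma_1,\dots,\gamma_{d^2}\in\Gamma$ and $0\neq\Delta_0\in O$ with
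$$\Delta_0\operatorname{End}(\mathfrak g)\subset\textstyle\sum_i O\operatorname{Ad}\gamma_i,\qquad \Delta_0\mathfrak g\subset[\mathfrak g,\mathfrak g].$$
Any fixed regular function on $\mathcal G$ maps $\Omega^l$ into $O_{Cl}$, for a constant $C$.

### 2.3 Known results

By strong approximation [We, Pi], the standing assumption and $p\ge5$ imply that the closure $\overline\Gamma$ is open in $\mathcal G(\widehat O)$. By the Tits alternative, $\Gamma$ is non-amenable. By Kesten's theorem, $\max_\gamma\mu^{*l}(\gamma)\le p^{-cl}$ for some $c>0$.

Put $k_\mathfrak p=O/\mathfrak p$ and $G_\mathfrak p=\mathcal G(k_\mathfrak p)$, so that $|G_\mathfrak p|\asymp|k_\mathfrak p|^d$. All but finitely many primes are *good*, meaning that $G_\mathfrak p$ is quasisimple with centre $\ker\operatorname{Ad}$ of bounded order prime to $p$, and that the following hold with uniform constants.

**(F1)** Nontrivial irreducible complex representations of $G_\mathfrak p$ have dimension at least $|k_\mathfrak p|^c$ [LS]. Consequently [Go], for some $0<c_1<1/2$, any three subsets of size greater than $|G_\mathfrak p|^{1-c_1}$ have product $G_\mathfrak p$.

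**(F2)** If $E$ generates $G_\mathfrak p$, then $|E^3|\ge c\min(|E|^{1+c},|G_\mathfrak p|)$ [BGT, PS].

**(F3)** There is a fixed finite list of $F$-linearly independent functions $f_i\in O[\mathcal G]$ with this property: if the $f_i$ are linearly independent on a subgroup $H\le G_\mathfrak p$, and $\chi(H)$ generates $k_\mathfrak p$, then $H=G_\mathfrak p$.

This follows from Larsen–Pink [LP, Theorems 0.5 and 0.6]. If the $f_i$ span the functions of a sufficiently large fixed degree, their theorem puts $\operatorname{Ad}H$ between the group of $k'$-points of a form of the adjoint group, for some finite field $k'$, and its derived group. Then $\chi(H)\subset k'$, so $k'\supset k_\mathfrak p$. Thus $H$ has bounded index in $G_\mathfrak p$, and (F1) gives equality for large $\mathfrak p$.

**(F4)** Every isomorphism $\operatorname{Ad}G_\mathfrak q\to\operatorname{Ad}G_\mathfrak p$, for good $\mathfrak p,\mathfrak q$, transforms traces by a field isomorphism $k_\mathfrak q\to k_\mathfrak p$. Indeed, such isomorphisms are composed of algebraic isomorphisms and field automorphisms [St].

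**(F5)** The group $\operatorname{Ad}G_\mathfrak p$ spans $\operatorname{End}(\mathfrak g/\mathfrak p\mathfrak g)$. The proportion of its elements with order divisible by $p$ is less than $1/(2d^4)$, because non-semisimple elements lie in a fixed proper subvariety.

## 3. Quotient sets

Let $\langle T\rangle_k$ be the set of sums of at most $k$ products, each of at most $k$ elements of $T$. Empty sums and products are allowed. Since $p$ is fixed, subtraction costs only a bounded number of additions. Put
$$Q_k(T)=\{a/b: a,b\in\langle T\rangle_k,\ b\ne0\}.$$

**Proposition 3.** *For every $\kappa>0$ there is $k$ with the following property. If $h\ge k$, and $T\subset O_h$ generates the field $F$ and has $|T|\ge p^{\kappa h}$, then $O_h\subset Q_k(T)$.*

*Proof.* Otherwise, take a counterexample $(h_j,T_j)$ for each $k=j$. Fix a nonprincipal ultrafilter, and denote ultraproducts by stars. The union $K=\bigcup_{k\in\mathbb N}Q_k(T)^*$ is a subfield of $F^*$.

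*There are boundedly many gaps.* Suppose $y_1,\dots,y_s\in O_h^*$ are linearly independent over $K$. For almost all $j$, the sum $y_1T+\dots+y_sT$ then has $|T|^s$ elements. It lies in $O_{2h+c_0}$, so $s\le 2r/\kappa$.

Thus the $K$-spans of the nested sets $O_{\lfloor\lambda h\rfloor}^*$, for $0<\lambda\le1$, have bounded dimension. They therefore equal a single space $V$ for all sufficiently small $\lambda$. Since $O_{\lfloor\lambda h\rfloor}O_{\lfloor\lambda h\rfloor}\subset O_{\lfloor3\lambda h\rfloor}$, the space $V$ is a ring. By the direct sum decomposition in (1), it contains $O_h^*$.

*The closure argument.* Let $y$ be a column vector whose entries form a $K$-basis of $V$. For $x\in O_h^*$, write $xy=R(x)y$ with $R(x)$ a matrix over $K$. There is a single $k$ such that all these entries lie in $Q_k(T)^*$. To see this, choose for each $j$ an element of $O_{h_j}$ requiring the largest $k$.

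For any fixed $k'$ and almost all $j$, the entries of $y$ satisfy no nontrivial linear relation with coefficients in $Q_{k'}(T_j)$. Take $k'$ large, and fix such an index $j\ge k$ with $h=h_j$ large. We obtain a map $R:O_h\to M_s(F)$, with entries in $Q_k(T)$, such that

- $R$ is additive;
- $R(xx')=R(x)R(x')$ whenever $x,x',xx'\in O_h$;
- $R(\tau)=\tau I$ for $\tau\in T\cup\{1\}$.

The ring $O$ is generated by $t,\omega_1,\dots,\omega_r$ subject to finitely many relations. Since $h$ is large, the matrices $R(t),R(\omega_i)$ satisfy these relations. They define a ring homomorphism $\widetilde R:O\to M_s(F)$. By multiplicativity and additivity, $\widetilde R=R$ on all of $O_h$.

The subring $\{x:\widetilde R(x)=xI\}$ contains $T$, so its fraction field is $F$. If $bx=a$ with $a,b$ in this subring and $b\neq 0$, then $b\widetilde R(x)=aI$. Hence $\widetilde R(x)=xI$ for every $x\in O$. Each $x\in O_h$ is therefore an entry of $R(x)$, and lies in $Q_k(T)$. This is a contradiction. ∎

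## 4. Sets on which the walk concentrates

**Lemma 4.** *For every $D$ there is $\rho<1$ with the following property. Let $\varphi$ be a $D$-dimensional representation of $\Gamma$ over any field. Suppose $1\in S=S^{-1}\subset\Gamma$ and $\mu^{*l}(S)>\rho^l$ for some $l\ge1$. Then the span of $\varphi(S^{D^2})$ contains $\varphi(N)$ for some Zariski-dense normal subgroup $N$ of $\Gamma$.*

*Proof.* For $\Lambda\le\Gamma$, let $\beta(\Lambda)$ be the infimum of the *defect* $\sum_{s\in\Omega}\|s\nu-\nu\|_1$ over probability measures $\nu$ on $\Gamma/\Lambda$. Call $\Lambda$ *closed* if $\Lambda=\varphi^{-1}(\operatorname{span}\varphi(\Lambda))$. Conjugates and intersections of closed subgroups are closed. Passing to a proper closed subgroup lowers the dimension of the span.

The spans of $\varphi(S^i)$ stabilize by $i=D^2$. Hence $\Lambda_0=\varphi^{-1}(\operatorname{span}\varphi(S^{D^2}))$ is a closed subgroup containing $S$. The norm of $\mu$ on $\ell^2(\Gamma/\Lambda_0)$ exceeds $\rho$. Squaring an almost invariant nonnegative unit vector gives $\beta(\Lambda_0)\le C\sqrt{1-\rho}$.

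Let $\Lambda$ be closed, and let $\nu$ be a measure on $\Gamma/\Lambda$ with defect $\varepsilon<1/3$. Consider the $\Gamma$-invariant set of pairs of points with different stabilizers.

- If its $\nu\otimes\nu$-measure is less than $1/3$, then the points with one particular stabilizer have mass greater than $2/3$. Every generator must normalize that stabilizer, so $\Lambda$ is normal.
- Otherwise, the normalized restriction of $\nu\otimes\nu$ has defect at most $6\varepsilon$. By averaging, the same holds on some orbit. This gives a proper closed subgroup $\Lambda'=\Lambda\cap g\Lambda g^{-1}$ with $\beta(\Lambda')\le6\varepsilon$.

After at most $D^2$ steps we reach a normal subgroup $N\le\Lambda_0$ with $\beta(N)\le C6^{D^2}\sqrt{1-\rho}$. The centre of $\Gamma$ is finite and $\Gamma$ is non-amenable, so $N$ is not central when $\rho$ is close to $1$. Since $G$ is almost simple, $N$ is Zariski dense. ∎

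**Corollary 5.** *There are $\rho<1$, $k_0$ and $c>0$ such that the following hold whenever $1\in S=S^{-1}$, $l$ is large and $\mu^{*l}(S)>\rho^l$.*

*(a) $\operatorname{Ad}(S^{k_0})$ spans $\operatorname{End}(\mathfrak g_F)$, and the functions $f_i$ of (F3) are linearly independent on $S^{k_0}$.*

*(b) $\chi(S^{k_0})$ has at least $p^{cl}$ elements and generates $F$.*

*Proof.* For (a), apply Lemma 4 to $\operatorname{Ad}$ and to a representation of $G$ having the $f_i$ among its matrix coefficients.

If the $\operatorname{Ad}\sigma_i$ form a basis, the $d^2$ values $\chi(\gamma\sigma_i)$ determine $\gamma$ up to the centre. Kesten's theorem shows that $|S|$ is exponentially large when $\rho$ is close to $1$. This gives the size bound, after increasing $k_0$.

Suppose $\chi(S^{k_0})$ lies in a proper subfield. That subfield is fixed by a nonidentity embedding $\iota:F\to\overline F$, or is killed by a nonzero derivation $\partial$ of $F$. In a basis of $\mathfrak g_F$, consider respectively the representation
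$$\begin{pmatrix}\operatorname{Ad}&0\\0&\iota\operatorname{Ad}\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}\operatorname{Ad}&\partial\operatorname{Ad}\\0&\operatorname{Ad}\end{pmatrix}.$$
The function $\chi-\iota\chi$, respectively $\partial\chi$, is linear in this representation. For $k_0\ge4d^2$, Lemma 4 shows that it vanishes on a Zariski-dense normal subgroup. By Lemma 2, $\chi(\Gamma)$ then lies in a proper subfield, a contradiction. ∎

### Asymptotic conventions

From now on, objects may depend on a suppressed index $j$, with a parameter $n=n_j\to\infty$. Limits and $o(n)$ are taken along a fixed nonprincipal ultrafilter, and assertions hold for almost all $j$. The quantities $k,L,\eta$ do not depend on $j$, and *bounded* means bounded independently of $j$. An $o(n)$ estimate proved for every sequence of elements of given finite sets holds uniformly on those sets, by choosing the worst element for each $j$. Put
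$$\delta(X)=\lim\frac{\log_p|X|}{n},\qquad[\mathfrak a]=\lim\frac{\deg\mathfrak a}{n}.$$
By smoothness and (2), $\delta(\mathcal G(O/\mathfrak a))=d[\mathfrak a]$ when $\deg\mathfrak a\le n$.

A symmetric set $S\subset\Gamma$ is **heavy** if $S\supset E^{-1}E$ for some $E$ with $\mu^{*n}(E)\ge p^{-o(n)}$. A symmetric subset of $\mathcal G(O/\mathfrak a)$ is heavy if its preimage in $\Gamma$ is. We use two properties.

**(H1)** There is an even $l_0=o(n)$ such that Corollary 5 applies to $S_l=S\cap\Omega^l$ for all even $l\in[l_0,2n]$. Indeed, some left translate of $E$ has $\mu^{*(l/2)}$-measure at least $\mu^{*n}(E)$. Hence $\mu^{*l}(S_l)\ge\mu^{*n}(E)^2$.

**(H2)** If a heavy set is covered by $p^{o(n)}$ left cosets of subgroups, possibly different ones, then one of these subgroups is heavy. Indeed, $E$ lies in a translate of the heavy set, and we pigeonhole.

**Lemma 6.** *Let $S\subset\Gamma$ be heavy. There are $\sigma_1,\dots,\sigma_{d^2}\in S^{k_0}$, a bounded $k$, and $0\ne\Delta\in O$ with $\deg\Delta=o(n)$, such that:*

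*(i) $\Delta\operatorname{End}(\mathfrak g)\subset\sum_iO\operatorname{Ad}\sigma_i$.*

*(ii) The scalar operator $\Delta$ is a sum of at most $k$ operators $\operatorname{Ad}u$ with $u\in S^k$. For every $\gamma\in\Gamma$, the scalar $\Delta\chi(\gamma)$ is a sum of at most $k$ operators $\operatorname{Ad}(u\gamma w)$ with $u,w\in S^k$.*

*Proof.* Choose $\sigma_i\in S_{l_0}^{k_0}$ such that the $b_i=\operatorname{Ad}\sigma_i$ form a basis. Let $b_i^\vee$ be the dual basis for the trace form. Let $B$ be the unital subring of the ultrapower $M_d(F^*)$ generated by the $b_i$. It spans $M_d(F^*)$, so it is a prime ring with a polynomial identity, and its centre consists of scalars.

Posner's theorem [Ro] says that inverting the nonzero central elements of such a ring gives a finite-dimensional central simple algebra. This algebra spans $M_d(F^*)$, so it is a form of $M_d(F^*)$, and hence it contains the $b_i^\vee$. Thus there is a nonzero scalar $\Delta\in B$ with all $\Delta b_i^\vee\in B$.

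Elements of $B$ are given by polynomials in the $b_i$ that do not depend on $j$. They therefore preserve $\mathfrak g$, and $\Delta\in O$ has degree $O(l_0)=o(n)$. The remaining claims follow from the identities
$$\Delta X=\sum_i\operatorname{tr}(X\Delta b_i^\vee)\,b_i,\qquad \Delta\operatorname{tr}(X)I=\sum_i b_iX(\Delta b_i^\vee).\qquad∎$$

## 5. A sum-product theorem for traces

Fix a heavy set $S\subset\Gamma$ and put $P_k=\langle\chi(S^k)\rangle_k$.

**Theorem 7.** *If $\deg\mathfrak a\le n$ and $\eta>0$, there is $k$ with $|P_k\bmod\mathfrak a|\ge p^{\deg\mathfrak a-\eta n}$.*

We first fill most of $O_h$ by random dilates, as in [EM, BKT], and then clear denominators.

**Lemma 8.** *For every $\eta>0$ there is an integer $C\ge1$ with the following property. Let $h\le n$ with $\lim h/n>0$, and let $z\in O_{h+1}$. Then there are $k$, a set $Y\subset O_h$ of density at least $p^{-\eta h}$, and $g\ne0$ with $\deg g\le Ch$, such that*
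$$\{g,gz\}\cup gY\subset P_k.$$

*Proof.* We may assume $\eta<1$. By (H1) and Corollary 5, there is a constant $\kappa>0$ such that, for every $h'\le n+1$ with $\lim h'/n>0$, the set $T_{h'}=\chi(S^{k_0})\cap O_{h'}$ generates $F$ and has at least $p^{\kappa h'}$ elements.

Put $h'=\lfloor\eta h/(4r)\rfloor$ and $U=O_{h-h'-c_0}$. Choose $s$, depending only on $\eta$, with $|T_{h'}|^s\ge|O_h|$. Take $x_1,\dots,x_s$ independently and uniformly in $U$. Two distinct tuples in $T_{h'}^s$ give the same value of $\sum x_i\tau_i$ with probability at most $1/|U|$. By Cauchy–Schwarz, for some choice of the $x_i$, the set $Y=\sum x_iT_{h'}\subset O_h$ satisfies
$$|Y|\ge|U|/2\ge p^{-\eta h}|O_h|.$$

By Proposition 3, the elements $x_1,\dots,x_s,z$ lie in $Q_{k_1}(T_{h+1})$, where $k_1$ depends only on $\kappa$. Let $g$ be the product of their denominators. The bound on $\deg g$ follows from (1). ∎

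*Proof of Theorem 7.* For ideals of degree at most $n$, define
$$\Phi(\mathfrak a)=\sup_k\delta(P_k\bmod\mathfrak a),\qquad \theta=\inf_{[\mathfrak a]>0}\frac{\Phi(\mathfrak a)}{[\mathfrak a]}.$$
The infimum is over all sequences of such ideals. We must show that $\theta=1$.

Suppose $gY\subset P_k$, and put $\mathfrak a_1=\gcd(\mathfrak a,g)$. In $O/\mathfrak a$, the translates of $gY$ by elements distinct modulo $\mathfrak a_1$ are disjoint. Each has $|Y\bmod\mathfrak a/\mathfrak a_1|$ elements. Therefore
$$\Phi(\mathfrak a)\ge\Phi(\mathfrak a_1)+\delta(Y\bmod\mathfrak a/\mathfrak a_1).\tag{4}$$
In particular, if $g\in P_k$, then
$$\Phi(\mathfrak a)\ge\Phi(\mathfrak a_1)+\Phi(\mathfrak a/\mathfrak a_1).\tag{5}$$

Suppose $\theta<1$. Put $\eta=(1-\theta)/16$, take $C$ from Lemma 8, and set $L=10C$. We show that
$$\Phi(\mathfrak a)\ge(\theta+\eta/L)[\mathfrak a]$$
whenever $[\mathfrak a]>0$, contradicting the definition of $\theta$. Write $\mathfrak a=\prod\mathfrak p^{e_\mathfrak p}$ and $m=\deg\mathfrak a$. Give $\mathfrak p$ the *weight* $e_\mathfrak p\deg\mathfrak p$.

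*Case 1: the primes with $e_\mathfrak p<L$ have total weight at least $m/2$.* Apply Lemma 8 with $h=\lceil m/L^2\rceil$ and $z=t^h$. The set $Y'=\sum_{i<L^2}t^{ih}Y$ has density at least $p^{-\eta L^2h}$ in $O_{L^2h}$. It therefore has at least that density modulo every divisor of $\mathfrak a$. Also $g^{L^2}Y'$ lies in some $P_k$.

The primes with $e_\mathfrak p<L$ that divide $g$ have weight at most $LCh\le m/4$. So $\mathfrak a_1=\gcd(\mathfrak a,g^{L^2})$ satisfies $[\mathfrak a/\mathfrak a_1]\ge[\mathfrak a]/4$. By (4),
$$\Phi(\mathfrak a)\ge\theta[\mathfrak a_1]+[\mathfrak a/\mathfrak a_1]-\eta[\mathfrak a]\ge(\theta+3\eta)[\mathfrak a].$$

*Case 2: the primes with $e_\mathfrak p\ge L$ have total weight at least $m/2$.* Put $h=\lceil m/L\rceil$. Choose a nonzero $z\in\mathbb F_p[t]$ of $t$-degree at most $h$ in the ideal $\prod\mathfrak p^{\lfloor e_\mathfrak p/L\rfloor}$. Apply Lemma 8, and put
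$$\mathfrak a_1=\gcd(\mathfrak a,g),\qquad\mathfrak a_2=\gcd(\mathfrak a,gz),\qquad\mathfrak c=\mathfrak a_2/\mathfrak a_1.$$

The primes with $v_\mathfrak p(g)>e_\mathfrak p/2$ have weight at most $2Ch\le m/4$. At every other prime with $e_\mathfrak p\ge L$, we have $v_\mathfrak p(\mathfrak c)\ge\lfloor e_\mathfrak p/L\rfloor\ge e_\mathfrak p/(2L)$. Hence $[\mathfrak c]\ge[\mathfrak a]/(8L)$.

Since $\mathfrak c\mid z$, the set $Y$ has density at least $p^{-\eta h}$ modulo $\mathfrak c$. Apply (5) to $gz$, and then (4) modulo $\mathfrak a_2$:
$$\Phi(\mathfrak a)\ge\theta[\mathfrak a/\mathfrak a_2]+\theta[\mathfrak a_1]+[\mathfrak c]-\frac{\eta[\mathfrak a]}L\ge\Big(\theta+\frac\eta L\Big)[\mathfrak a].\qquad∎$$

## 6. Three lemmas on the finite groups

**Lemma 9.** *Let $S\subset\Gamma$ be heavy, let $\mathfrak r$ be square-free of degree at most $n$, and let $\eta>0$. Some bounded power of $S$ contains a bounded set $\Sigma\ni1$ that generates $G_\mathfrak p$ for all $\mathfrak p\mid\mathfrak r$ outside a set of total degree at most $\eta n$.*

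*Proof.* By Corollary 5(a), there are elements $\sigma_{i'}\in S_{l_0}^{k_0}$ with $\det(f_i(\sigma_{i'}))\ne0$. This determinant has degree $o(n)$. So the $f_i$ remain independent on these elements modulo all primes outside a set of total degree $o(n)$.

Consider the elements of $O/\mathfrak r$ that lie in a proper subfield of $k_\mathfrak p$ at a set of primes of total degree at least $\eta n/2$. By (2), there are $p^{o(n)}$ ways to choose the primes and subfields. So there are at most $p^{\deg\mathfrak r-\eta n/4+o(n)}$ such elements.

By Theorem 7, some element of some $P_k$ is not among them. It is a polynomial in the traces of at most $k^2$ elements of $S^k$. Adjoin these elements and $1$ to the $\sigma_{i'}$, and apply (F3). ∎

Write $H$ for Shannon entropy. The counting in the next proof follows [Ta1].

**Lemma 10.** *Let $\mathfrak p$ be good and let $\Sigma\ni1$ generate $G_\mathfrak p$. Let $X,Y$ be independent and uniform on two subsets of $G_\mathfrak p$, each of size $D$. Put $\varepsilon=\sum_{s\in\Sigma}(H(XsY)-\log D)$. Then*
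$$\min\big(\log D,\ \log(|G_\mathfrak p|/D)\big)\le C_{|\Sigma|}(\varepsilon+1).$$

*Proof.* The law $\nu_s$ of $XsY$ is bounded by $1/D$. So $-\sum_s\log(D\nu_s(XsY))$ is a sum of nonnegative terms, and its mean is $\varepsilon$. Put $K=e^{10\varepsilon}$ and $C_s=\{\nu_s\ge1/(KD)\}$, so that $|C_s|\le KD$. By Markov's inequality, with probability at least $9/10$ we have $XsY\in C_s$ for all $s$.

Let $B$ be the set of values $x$ for which this holds for at least $2D/3$ values $y$. Then $b=|B|\ge D/2$. For $x,x'\in B$, the identity $xsx'^{-1}=(xsy)(x'y)^{-1}$ gives at least $D/3$ representations in $C_sC_1^{-1}$. Thus $W=B\Sigma B^{-1}$ satisfies $|W|\le K_1b$, where $K_1=6|\Sigma|K^2$.

Let $r(u)$ count the representations $u=x^{-1}x'$ with $x,x'\in B$. The equation $x_1^{-1}x_2=x_3^{-1}x_4$ is equivalent to $x_2x_4^{-1}=x_1x_3^{-1}$, so Cauchy–Schwarz gives $\sum r(u)^2\ge b^3/K_1$. Therefore $U=\{u:r(u)\ge b/(2K_1)\}$ contains $1$ and has at least $b/(2K_1)$ elements.

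Fix $x_0\in B$. For $g=s_1u_1s_2u_2s_3u_3\in(\Sigma U)^3$, each choice of representations $u_i=x_i^{-1}x_i'$ gives a different factorization
$$x_0gx_0^{-1}=(x_0s_1x_1^{-1})(x_1's_2x_2^{-1})(x_2's_3x_3^{-1})(x_3'x_0^{-1})$$
into four elements of $W$. Hence $|(\Sigma U)^3|\le8K_1^7b$. Since $\Sigma U$ generates $G_\mathfrak p$, (F2) shows that either $D$ or $|G_\mathfrak p|/D$ is at most $K_1^{O(1)}$. ∎

The ring $O/\mathfrak p^e\cong k_\mathfrak p[u]/(u^e)$ contains a unique copy of $k_\mathfrak p$, its *coefficient field*.

**Lemma 11.** *Let $\mathfrak p$ be good. Suppose $M\le\mathrm{GL}(\mathfrak g/\mathfrak p^e\mathfrak g)$ maps isomorphically onto $\operatorname{Ad}G_\mathfrak p$ under reduction. Then all traces of $M$ lie in the coefficient field.*

*Proof.* Put $q=|k_\mathfrak p|$. If $x\in M$ has order prime to $p$, then $x=x^{q^i}$ for arbitrarily large $i$. So $\operatorname{tr}x=(\operatorname{tr}x)^{q^i}$ lies in $k_\mathfrak p$.

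Now let $x\in M$ be arbitrary. By (F5), $M$ contains a basis $x_1,\dots,x_{d^2}$ of the matrix algebra. By (F5) and a union bound, we can choose $y\in M$ so that all $b_i=yx_i$ have order prime to $p$. We can then choose $z\in M$ so that all $xzx_j$ and all $b_izx_j$ have order prime to $p$.

Write $x=\sum\lambda_ib_i$. The equations
$$\operatorname{tr}(xzx_j)=\sum_i\lambda_i\operatorname{tr}(b_izx_j)$$
form an invertible linear system over $k_\mathfrak p$. Thus $\lambda_i\in k_\mathfrak p$, and $\operatorname{tr}x=\sum\lambda_i\operatorname{tr}b_i\in k_\mathfrak p$. ∎

## 7. Heavy approximate groups are large

**Theorem 12.** *Let $\deg\mathfrak a\le n$. Let $A\subset\mathcal G(O/\mathfrak a)$ be heavy, with $\delta(A^k)=\delta(A)$ for every $k$. Then $\delta(A)=d[\mathfrak a]$.*

*Proof.* For $\mathfrak b\mid\mathfrak a$, put $\operatorname{def}(\mathfrak b)=d[\mathfrak b]-\delta(\pi_\mathfrak bA)$. If $\mathfrak b\mid\mathfrak b'\mid\mathfrak a$, then
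$$\operatorname{def}(\mathfrak b)\le\operatorname{def}(\mathfrak b')\le\operatorname{def}(\mathfrak b)+d[\mathfrak b'/\mathfrak b].$$
Among divisors with $\operatorname{def}(\mathfrak b)=\operatorname{def}(\mathfrak a)$, the infimum of $[\mathfrak b]$ is attained, by diagonalizing a minimizing sequence. Replace $\mathfrak a$ by a minimizer and $A$ by its projection. We may then assume
$$\operatorname{def}(\mathfrak b)\ge\operatorname{def}(\mathfrak a)\ \Longrightarrow\ [\mathfrak a/\mathfrak b]=0.\tag{6}$$

Write $\mathfrak a=\prod\mathfrak p^{e_\mathfrak p}$, let $\mathfrak r$ be its radical, and let $S$ be the preimage of $A$ in $\Gamma$. The *level* $\operatorname{lev}x$ of $x\in\mathcal G(O/\mathfrak a)$ is the greatest divisor of $\mathfrak a$ modulo which $x\equiv1$.

**Step 1.** *Suppose $x$ lies in a bounded power of $A$ and has level $\mathfrak b$. If $\mathfrak a'=\gcd(\mathfrak a,\mathfrak b^2)$ satisfies $[\mathfrak a/\mathfrak a']=0$, then $[\mathfrak a/\mathfrak b]=0$.*

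By (3), $x$ defines a vector $v\in V=\mathfrak b\mathfrak g/\mathfrak a'\mathfrak g$ with $\operatorname{End}(\mathfrak g)v=V$. Take $\sigma_i$ and $\Delta$ from Lemma 6. Given $\eta>0$, take $k$ from Theorem 7 for $\mathfrak a'$. Consider the additive map
$$(O/\mathfrak a')^{d^2}\to V,\qquad(\lambda_i)\mapsto\Delta^k\sum_i\lambda_i\operatorname{Ad}(\sigma_i)v.$$
Its image contains $\Delta^{k+1}V$, so it has index $p^{o(n)}$. The tuples with all $\lambda_i\in P_k$ therefore give a subset of $V$ of density at least $p^{-d^2\eta n-o(n)}$.

By Lemma 6(ii), every vector in this subset is a bounded sum of vectors $\operatorname{Ad}(\gamma)v$, with $\gamma$ in a bounded power of $S$. So the subset lies in a bounded power of $\pi_{\mathfrak a'}A$, and it lies in the kernel of $\pi_\mathfrak b$. Hence
$$\delta(A)\ge\delta(\pi_\mathfrak bA)+d[\mathfrak a/\mathfrak b]-d^2\eta.$$
Let $\eta\to0$ and apply (6).

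**Step 2.** *Suppose $x$ lies in a bounded power of $A$ and has level $\mathfrak b$, with $\mathfrak a\mid\mathfrak b^L$ for a fixed $L$. Then $[\mathfrak a/\mathfrak b]=0$.*

We use induction on $L$, taking commutators as in [BG2, BV]. By Step 1, we may assume $[\mathfrak a/\gcd(\mathfrak a,\mathfrak b^2)]>0$. In particular $L\ge3$. Put
$$\mathfrak c=\gcd(\mathfrak a,\mathfrak b^3)/\gcd(\mathfrak a,\mathfrak b^2).$$
The ideal $\mathfrak a/\gcd(\mathfrak a,\mathfrak b^2)$ divides $\mathfrak c^L$, so $[\mathfrak c]>0$.

Let $y_{ii'}=[\sigma_ix\sigma_i^{-1},\sigma_{i'}x\sigma_{i'}^{-1}]$. Its level is divisible by $\gcd(\mathfrak a,\mathfrak b^2)$. The induction hypothesis, with $\lceil L/2\rceil$, gives $[\mathfrak a/\operatorname{lev}y_{ii'}]=0$.

Let $\mathfrak p\mid\mathfrak c$, with uniformizer $u$, and put $m=v_\mathfrak p(\mathfrak b)$. Then $m\ge1$ and $e_\mathfrak p>2m$. Lift $x$ to $\mathcal G(O_\mathfrak p)$. In a matrix embedding, $x\equiv1+u^m\xi\pmod{u^{2m}}$ with $\xi\in\mathfrak g_\mathfrak p$ primitive, and
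$$y_{ii'}\equiv1+u^{2m}[\operatorname{Ad}(\sigma_i)\xi,\operatorname{Ad}(\sigma_{i'})\xi]\pmod{u^{3m}}.$$
The $O_\mathfrak p$-span of these brackets contains $\Delta^2\Delta_0\mathfrak g_\mathfrak p$. So for some $i,i'$,
$$v_\mathfrak p(\mathfrak a/\operatorname{lev}y_{ii'})\ge v_\mathfrak p(\mathfrak c)-v_\mathfrak p(\Delta^2\Delta_0).$$
Summing over primes gives $\sum_{i,i'}[\mathfrak a/\operatorname{lev}y_{ii'}]\ge[\mathfrak c]>0$, a contradiction.

**Step 3.** *We have $\delta(A)=\delta(\pi_\mathfrak rA)$.*

Let $\mathfrak b_L=\prod\mathfrak p^{\lceil e_\mathfrak p/L\rceil}$. By Step 2, $A^2\cap\mathcal G[\mathfrak b_L]$ lies in a union of subgroups $\mathcal G[\mathfrak b]$ of order $p^{o(n)}$. By (2), there are $p^{o(n)}$ of these. Therefore
$$\delta(A)=\delta(\pi_{\mathfrak b_L}A)\le\delta(\pi_\mathfrak rA)+d/L.$$
Let $L\to\infty$.

**Step 4.** *There is a set $I$ of good prime factors of $\mathfrak a$ such that the projection $\pi_I$ to $Q=\prod_{\mathfrak p\in I}G_\mathfrak p$ satisfies $\pi_I(A^3)=Q$ and $\delta(A)=\delta(Q)$.*

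We use entropy along a regular tree, as in [Va]. Order the prime factors, with corresponding groups $G_1,G_2,\dots$, and view $\pi_\mathfrak rA$ as a tree of initial segments. By dyadic pigeonholing and pruning from the leaves upward, we find $B\subset\pi_\mathfrak rA$ in which each vertex at depth $i-1$ has exactly $D_i$ children. The loss is at most $\prod_i2(1+\log_2|G_i|)$, which is $p^{o(n)}$ by (2).

Fix $\eta>0$ and take $\Sigma$ from Lemma 9. Let $X,Y$ be independent and uniform on $B$. For $s\in\Sigma$, the variable $XsY$ takes values in a bounded power of $\pi_\mathfrak rA$. By Step 3 and the chain rule,
$$\sum_i\log D_i+o(n)\ge H(XsY)\ge\sum_iH(X_is_iY_i\mid X_{<i},Y_{<i}).$$
For every value of the conditioning, $X_i$ and $Y_i$ are independent and uniform on sets of size $D_i$. In particular, the $i$th entropy is at least $\log D_i$.

Sum over $s$, and apply Lemma 10 at each good prime where $\Sigma$ generates. The other primes have total degree at most $\eta n+O(1)$. Since there are $o(n)$ primes and $\eta$ is arbitrary,
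$$\sum_i\min\big(\log D_i,\log(|G_i|/D_i)\big)=o(n).$$

Let $I$ consist of the good primes with $D_i>|G_i|^{1-c_1}$. The last estimate gives $\delta(B)=\delta(Q)$. Given an element of $Q$, construct three paths in the tree one level at a time, using (F1) at each level in $I$ to obtain the required product. This shows $\pi_I(A^3)=Q$.

**Step 5.** *Construction of a heavy subgroup.*

By Step 4, $\delta(A^k\cap\ker\pi_I)=0$ for every $k$. So an element $x\in A^k\cap\ker\pi_I$ has only $p^{o(n)}$ conjugates under $A$. By (H2), its centralizer is heavy.

Apply Lemma 6(i) to the preimage of this centralizer. It shows that $\operatorname{Ad}x$ is a unit scalar $\lambda$ modulo $\mathfrak a/\gcd(\mathfrak a,\Delta')$, for some $\Delta'$ of degree $o(n)$. Since $\operatorname{Ad}x$ preserves brackets, $\Delta_0(\lambda^2-\lambda)=0$ there. Hence $\operatorname{Ad}x\equiv1$ modulo a divisor $\mathfrak a_x$ with $[\mathfrak a/\mathfrak a_x]=0$.

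Put $e'_\mathfrak p=\lfloor e_\mathfrak p/2\rfloor+1$, and let $\alpha_\mathfrak p$ be $\operatorname{Ad}$ modulo $\mathfrak p^{e'_\mathfrak p}$. If $\alpha_\mathfrak p(x)\ne1$, then $v_\mathfrak p(\mathfrak a/\mathfrak a_x)\ge e_\mathfrak p/2$. Give $\mathfrak p$ the weight $e_\mathfrak p\deg\mathfrak p$ as before. Then, uniformly for $x\in A^k\cap\ker\pi_I$,
$$\{\mathfrak p:\alpha_\mathfrak p(x)\ne1\}\ \text{ has weight }o(n).\tag{7}$$

Choose a section $\psi:Q\to A^3$ of $\pi_I$. Apply (7) to $\psi(y)\psi(y')\psi(yy')^{-1}$ and average over $y,y'$. For all primes in a set $J$ whose complement has weight $o(n)$, the map $\alpha_\mathfrak p\psi$ is multiplicative on at least $99\%$ of pairs.

A map between finite groups with this property agrees with a homomorphism on at least $90\%$ of its domain [BCLR]. (Approximate homomorphisms are also used to combine moduli in [TZ].) For $\mathfrak p\in J$, call this homomorphism
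$$\phi_\mathfrak p:Q\to\alpha_\mathfrak p(\mathcal G(O/\mathfrak a)).$$

Let $x\in A$ and $\mathfrak p\in J$. For at least $80\%$ of $y\in Q$,
$$\alpha_\mathfrak p\big(x\,\psi(y)\,\psi(\pi_I(x)y)^{-1}\big)=\alpha_\mathfrak p(x)\,\phi_\mathfrak p(\pi_Ix)^{-1}.$$
By (7) and averaging, the primes of $J$ with $\alpha_\mathfrak p(x)\ne\phi_\mathfrak p(\pi_Ix)$ have weight $o(n)$. There are only $p^{o(n)}$ possibilities for this set of primes. By (H2), after deleting one such set from $J$, the subgroup
$$M=\{x\in\mathcal G(O/\mathfrak a):\alpha_\mathfrak p(x)=\phi_\mathfrak p(\pi_Ix)\text{ for all }\mathfrak p\in J\}$$
is heavy.

**Step 6.** *The traces of this subgroup.*

The group $Q$ has no composition factor of order $p$, so $\phi_\mathfrak p(Q)$ has no nontrivial normal $p$-subgroup. Hence reduction modulo $\mathfrak p$ is injective on $\phi_\mathfrak p(Q)$.

Let $J_0$ be the set of good primes in $J$ at which $M$ surjects onto $G_\mathfrak p$. By Lemma 9, applied for every $\eta>0$, we have $\sum_{\mathfrak p\in J\setminus J_0}\deg\mathfrak p=o(n)$. Let $M'\le M$ consist of the elements that are trivial modulo all primes of $J\setminus J_0$. It has index $p^{o(n)}$, so it is heavy. Let $x\in M'$.

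- If $\mathfrak p\in J\setminus J_0$, injectivity gives $\alpha_\mathfrak p(x)=1$. So $\chi(x)\equiv d\pmod{\mathfrak p^{e'_\mathfrak p}}$.
- If $\mathfrak p\in J_0$, then $\phi_\mathfrak p(Q)\cong\operatorname{Ad}G_\mathfrak p$ is nonabelian simple. So $\phi_\mathfrak p$ factors through an isomorphism from $\operatorname{Ad}G_\mathfrak q$, for one $\mathfrak q\in I$. By (F4) and Lemma 11, $\chi(x)\bmod\mathfrak p^{e'_\mathfrak p}$ is the image of $\chi(x)\bmod\mathfrak q$ under a fixed isomorphism from $k_\mathfrak q$ onto the coefficient field.

Thus, modulo $\prod_{\mathfrak p\in J}\mathfrak p^{e'_\mathfrak p}$, the set $\chi(M')$ lies in a homomorphic image of the ring $\mathbb F_p\times\prod_{\mathfrak q\in I}k_\mathfrak q$. Apply Theorem 7 to the preimage of $M'$. Since the complement of $J$ has weight $o(n)$, we obtain
$$\sum_{\mathfrak p\mid\mathfrak a}\big(\lfloor e_\mathfrak p/2\rfloor+1\big)\deg\mathfrak p\le\sum_{\mathfrak q\in I}\deg\mathfrak q+o(n).$$
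So both $\sum\lfloor e_\mathfrak p/2\rfloor\deg\mathfrak p$ and $\sum_{\mathfrak p\notin I}\deg\mathfrak p$ are $o(n)$. As $e-1\le2\lfloor e/2\rfloor$, it follows that $\deg\mathfrak a=\sum_{\mathfrak q\in I}\deg\mathfrak q+o(n)$. Hence $\delta(A)=\delta(Q)=d[\mathfrak a]$. ∎

## 8. The spectral gap

Fix an ideal $\mathfrak a_0$, divisible by all primes that are not good, with $\mathcal G[\mathfrak a_0]\subset\overline\Gamma$. Let $\Pi$ be a continuous irreducible complex representation of $\overline\Gamma$. Its *conductor* is a minimal multiple $\mathfrak a$ of $\mathfrak a_0$ such that $\Pi$ is trivial on $\mathcal G[\mathfrak a]$.

**Lemma 13.** *There is $c>0$ such that $\dim\Pi\ge c\,p^{c\deg\mathfrak a}$.*

*Proof.* Suppose $\mathfrak p\nmid\mathfrak a_0$ and $e_\mathfrak p=1$. Then $G_\mathfrak p$ is a direct factor of $\overline\Gamma/\mathcal G[\mathfrak a]$ on which $\Pi$ is nontrivial. By (F1), $\dim\Pi$ is at least the product of $|k_\mathfrak p|^c$ over these primes.

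Put $\mathfrak b=\operatorname{lcm}(\mathfrak a_0,\prod\mathfrak p^{\lceil e_\mathfrak p/2\rceil})$. Since
$$\deg\mathfrak a\le\sum_{e_\mathfrak p=1}\deg\mathfrak p+3\deg(\mathfrak a/\mathfrak b)+O(1),$$
it remains to prove that $\dim\Pi$ is exponentially large in $\deg(\mathfrak a/\mathfrak b)$.

By Clifford's theorem, the characters of $V=\mathfrak b\mathfrak g/\mathfrak a\mathfrak g$ occurring in $\Pi$ form one $\Gamma$-orbit, of size at most $\dim\Pi$. Let $\xi$ be one of them. Let $\Lambda$ be the common stabilizer of the characters $\xi\circ\operatorname{Ad}\gamma_i$, with $\gamma_i$ as in §2.2. Then $[\Gamma:\Lambda]\le(\dim\Pi)^{d^2}$.

For $\gamma\in\Lambda$, the character $\xi$ is trivial on $\sum_i\operatorname{Ad}\gamma_i(\operatorname{Ad}\gamma-1)V$. It is therefore trivial on the $\operatorname{End}(\mathfrak g)$-module generated by $\Delta_0(\operatorname{Ad}\gamma-1)V$. This module is $\Gamma$-invariant, so $\Pi$ is trivial on it. By (3) and minimality of $\mathfrak a$, it is zero. Thus
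$$\Delta_0(\operatorname{Ad}\gamma-1)\equiv0\pmod{\mathfrak a/\mathfrak b}.$$

If also $\gamma\in\Omega^{2l}$ with $l\le c'\deg(\mathfrak a/\mathfrak b)-C'$, then (1) forces $\operatorname{Ad}\gamma=1$. Hence $[\Gamma:\Lambda]\ge|\Omega^l|/|Z(\Gamma)|$, which grows exponentially in $l$. ∎

We also need the weighted Balog–Szemerédi–Gowers theorem [Ta2, Lemma 1.4.1]. Let $\nu$ be a symmetric probability measure on a finite group, with $\|\nu*\nu\|_2\ge\|\nu\|_2/K$ and $K\ge2$. Then there is a $K^{O(1)}$-approximate subgroup $A_0$ with $|A_0|\le K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(xA_0)\ge K^{-O(1)}$ for some $x$.

*Proof of Theorem 1.* Suppose the theorem fails. Then there is a sequence of nontrivial irreducible representations $\Pi$ of $\overline\Gamma$ such that $\Pi(\mu)$ has an eigenvalue $\lambda<1$ with $\lambda\to1$. Let $\mathfrak a$ be the conductor, $n=\deg\mathfrak a$, and $\Gamma_\mathfrak a=\pi_\mathfrak a\Gamma$. Only finitely many representations have conductor of bounded degree, so $n\to\infty$.

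Choose integers $N\to\infty$ with $2^N(1-\lambda)\to0$. The eigenvalue $\lambda$ has multiplicity at least $\dim\Pi$ in $\ell^2(\Gamma_\mathfrak a)$. By Lemma 13, the measures $\nu_l=\pi_\mathfrak a\mu^{*l}$ satisfy
$$\|\nu_l\|_2^2\ge\frac{\lambda^{2l}\dim\Pi}{|\Gamma_\mathfrak a|}\ge p^{-(d-c)n-o(n)}\qquad(l\le2^Nn).$$

All these norms lie between $|\Gamma_\mathfrak a|^{-1/2}$ and $1$. So for some $l=2^in$ with $0\le i<N$,
$$\|\nu_{2l}\|_2\ge|\Gamma_\mathfrak a|^{-1/(2N)}\|\nu_l\|_2=p^{-o(n)}\|\nu_l\|_2.$$
We obtain a $p^{o(n)}$-approximate subgroup $A_0$ with $\delta(A_0)\le d-c$ and $\nu_l(xA_0)\ge p^{-o(n)}$.

Since $l\ge n$, some left translate of $A_0$ has $\nu_n$-measure at least $p^{-o(n)}$. Thus $A=A_0^2$ is heavy, and $\delta(A^k)=\delta(A)\le d-c$ for every $k$. But $[\mathfrak a]=1$, so Theorem 12 gives $\delta(A)=d$. This contradiction proves Theorem 1. ∎
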